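\documentclass[10pt,a4paper]{article}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{enumitem}
\usepackage[a4paper,textwidth=15cm,textheight=23cm,centering]{geometry}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=black]{hyperref}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\sv}{\mathsf{v}}
\newcommand{\eps}{\varepsilon}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
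\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{Conditioning on Grids and Singular Stochastic Heat Equations\\
in the Full Subcritical Regime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We consider the stochastic heat equation on the circle with additive
space-time white noise and reaction term $F+b$, where $F$ is dissipative and
$b\in\cC^\gamma(\R)$ is a distribution. Scaling suggests that the noise
controls $b$ whenever $\gamma>-3$, whereas the published theory stops at
$\gamma>-3/2$. We construct the solution for every $\gamma>-3$. After one
explicit quadratic counterterm is subtracted, the regularised equations
converge in law to a reversible Markov process which does not depend on the
regularisation. The exponent $-3$ is optimal. The counterterm cannot be omitted
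in general below $-2$, but it is not needed when $b$ is the derivative of a
finite measure, such as $\delta_0'$. Convergence holds from equilibrium, and
from every deterministic initial condition outside a set which is meagre, has
zero Gibbs measure, and is countable along constant shifts. The proof shows that
conditioning the Gibbs measure on a fine grid almost commutes with the gradient.
\end{abstract}

\medskip

\noindent\textbf{MSC2020 subject classification: }
60H15, 60H50, 60H17, 31C25.

\tableofcontents

\section{Introduction}\label{sec:intro}

Let $\T=\R/\Z$ and let $\xi$ be a space-time white noise on
$[0,\infty)\times\T$. This paper is about the formal scalar equation
\begin{align}\label{eq:main}
 \partial_tu=\tfrac12\partial_x^2u+F(u)+b(u)+\xi .
\end{align}
The function $F$ is smooth and dissipative, and may grow superlinearly. The
drift $b$ belongs to the Besov--H\"older space $\cC^\gamma(\R)$ with $\gamma<0$,
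so that $b(u)$ has no pointwise meaning.

The rescaled field $\lambda^{-1/2}u(\lambda^2t,\lambda x)$ has singular drift
$\lambda^{3/2}b(\lambda^{1/2}\,\cdot)$, whose norm is of order
$\lambda^{(3+\gamma)/2}$. The noise therefore dominates at small scales exactly
when $\gamma>-3$. We give a meaning to \eqref{eq:main} in this whole range.

\paragraph{Regularisation by noise.}
An SDE driven by a fractional Brownian motion of index $H$ is strongly well
posed for drifts of regularity $\gamma>1-1/(2H)$ \cite{CG,Le}. For $H\le1/2$ it
is weakly well posed for $\gamma>1/2-1/(2H)$ \cite{BM}. At a fixed point in
space the solution of \eqref{eq:main} resembles a fractional Brownian motion
with $H=1/4$, and the known results follow this analogy. Gy\"ongy and Pardoux
\cite{GP} treated measurable drifts. Athreya, Butkovsky, L\^e, and Mytnik
\cite{ABLM} proved strong well-posedness for $\gamma>-1$ and for finite
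measures, and weak existence for $\gamma>-3/2$. Butkovsky and Mytnik \cite{BM}
proved weak uniqueness, and convergence in law of smooth approximations, for
$\gamma>-3/2$. Multiplicative noise is considered in \cite{DHoL}. These
thresholds leave out half of the subcritical range of negative exponents. In
particular, they exclude $b=\delta_0'$, which describes an interface rewarded
for its local time at zero.

\paragraph{Gradient dynamics.}
For smooth drifts, \eqref{eq:main} is reversible with respect to a Gibbs
measure on paths \cite{Funaki,HSV} and can be described by a Dirichlet form
\cite{AR}. Bounebache and Zambotti \cite{BZ} used this description for drifts
which are measures, and proved Mosco convergence of approximations; see
\cite{GW} for a generalisation. In these applications the potential is a
function, and the Gibbs measure has a density with respect to a Gaussian
measure. Some more singular potentials are accessible through convexity, as for
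reflected equations \cite{NP}, or through exact formulae, as for Bessel SPDEs
\cite{EAZ}. We know of no published result for general drifts of regularity
$\gamma\le-3/2$.

\paragraph{The combined regime.}
Singular and dissipative drifts were studied together, for fractional SDEs, by
Dareiotis, Haress, and L\^e \cite{DHL25} and by M\k{a}dry and Mayorcas
\cite{MM}. The starting point of the present work is \cite{DHL26}, where the
dissipation is allowed to be superlinear and invariant measures are left as an
open question. In \cite{DHL25}, the finite-dimensional equation is introduced as
a simplified version of \eqref{eq:main}, and \cite{DHL26} cites interface models
among its motivations. We work with the interface model itself, and we reverse
the usual order: the invariant measure is constructed first, and the dynamics is
obtained from it.

\paragraph{The role of the counterterm.}
Up to a smooth remainder, we may write $b=-\frac14A'''$ with
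$A\in\cC^{\gamma+3}$. Thus $\gamma>-3$ says precisely that $A$ is H\"older
continuous. For smooth $A$, the drift
\begin{align}\label{eq:miura}
 -\tfrac14A'''-\tfrac12A'A''
\end{align}
leaves invariant the loop measure of the diffusion $dY=A'(Y)\,dx+dB$, in which
the space variable $x$ plays the role of time \cite{HSV}. This diffusion is
defined for every continuous $A$ by means of its scale function; see, for
instance, \cite{FRW}. The second term of \eqref{eq:miura} has in general no
limit under regularisation when $\gamma<-2$, and it is our counterterm.

\paragraph{Main results.}
Let $\gamma>-3$. Theorem~\ref{thm:main} states that the gradient form of the
Gibbs measure is closable, and that the renormalised equations converge in law
to the associated Markov process. The approximating drifts need only be bounded
in $\cC^\gamma$ and converge as distributions. Theorem~\ref{thm:initial} treats
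deterministic initial conditions and also allows $F=0$.
Theorem~\ref{thm:counterterm} describes when the counterterm can be dropped, and
Remark~\ref{rem:sharp} shows that the convergence fails at $\gamma=-3$. All
these statements concern laws. We do not address pathwise uniqueness.

\paragraph{Main difficulties and strategy.}
Each Picard iteration over a time step $h$ gains only a factor
$h^{(3+\gamma)/4}$. A sewing argument would therefore need expansions whose
length diverges as $\gamma\downarrow-3$. The usual arguments for Dirichlet forms
do not apply either, since no density with respect to a Gaussian measure, and no
integration by parts along fixed directions, is available.

We use instead the Markov property of the Gibbs measure in space. Given the
values on a dyadic grid, the midpoints are independent. When a grid value is
moved at unit speed, the quantiles of an adjacent midpoint move at speed $1/2$
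in the Gaussian case. We show that, on typical configurations, this remains true
up to a positive power of the mesh, as soon as $A$ is H\"older continuous. These
errors are summable over scales. Hence any functional can be replaced by a
function of finitely many point values, with almost no increase of energy.
Point evaluations have infinite energy, but averaging over the position of the
grid returns a functional whose energy is exactly the discrete one. Together,
the two operations reduce the comparison of two infinite-dimensional resolvents
to the comparison of two finite-dimensional densities.

Several ideas are borrowed. Estimating the gradients of successive conditional
expectations is the principle of the martingale method of Lu and Yau \cite{LY}
and of the two-scale method of \cite{GOVW}. The variational approach to
convergence of semigroups is due to Mosco \cite{Mosco}, and to Kuwae and Shioya
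\cite{KS} for varying measures. We also use Davies' exponential tilting
\cite{Davies} and the time-reversal argument of Lyons and Zheng \cite{LZ}.

\paragraph{Organisation of the paper.}
The assumptions and results are stated in Section~\ref{sec:framework}.
Section~\ref{sec:prelim} contains heat kernel estimates and basic properties of
the Gibbs measure. The commutation estimate is proved in
Section~\ref{sec:grid}, and its consequences for the Dirichlet form in
Section~\ref{sec:stability}. Section~\ref{sec:proofs} completes the proofs.

\section{Framework and main results}\label{sec:framework}

\subsection{Notation}

Let $\X=C(\T)$, with the supremum norm. For $\varphi,\psi\in\X$, the relation
$\varphi<\psi$ means strict inequality at every point. The inner product of
$L_2(\T)$ is $\langle\cdot,\cdot\rangle$, and that of $L_2(\mu)$ is
$\langle\cdot,\cdot\rangle_\mu$. We write
$g_t(y)=(2\pi t)^{-1/2}e^{-y^2/(2t)}$ and
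$\cC^\gamma=B^\gamma_{\infty,\infty}(\R)$. The class $\mathscr C$ of cylinder
functions consists of the maps
\[
 f(u)=\Phi\bigl(\langle u,h_1\rangle,\ldots,\langle u,h_r\rangle\bigr),
 \qquad \Phi\in C_b^\infty(\R^r),\quad h_1,\ldots,h_r\in C^\infty(\T).
\]
The $L_2(\T)$-gradient of such a function is $Df=\sum_i\partial_i\Phi\,h_i$.

\subsection{Structural assumptions}

\begin{assumption}[Singular drift]\label{ass:b}
We have $b\in\cC^\gamma$ for some $\gamma\in(-3,-2)$. We set
$\theta:=\gamma+3\in(0,1)$.
\end{assumption}

The spaces $\cC^\gamma$ are nested, so this covers every regularity above $-3$.

\begin{assumption}[Dissipative drift]\label{ass:F}
We have $F\in C^\infty(\R)$, and there are $k,\kappa_1>0$ and
$\kappa_2,\kappa_3,\kappa_4\ge0$ such that, for all $y\in\R$,
\[
 yF(y)\le-\kappa_1|y|^{k+1}+\kappa_2,\qquad
 |F(y)|\le\kappa_3(1+|y|^k),\qquad F'(y)\le\kappa_4 .
\]
\end{assumption}

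Fix a real, even Schwartz function $\varrho$ whose Fourier transform has compact
support and equals one near the origin. Define $A$ and $V$ by
\begin{align}\label{eq:AV}
 \widehat A(\omega):=-4\,\frac{1-\widehat\varrho(\omega)}{(i\omega)^3}\,
 \widehat b(\omega),
 \qquad
 V(y):=-2\int_0^y(F+\varrho*b)(z)\,dz .
\end{align}
Then $A\in\cC^\theta$ and $F+b=-\frac14A'''-\frac12V'$.

A sequence $(b_n)\subset C_b^\infty(\R)$ is an \emph{admissible approximation}
of $b$ if it is bounded in $\cC^\gamma$ and converges to $b$ as a tempered
distribution. An example is $b_n=g_{1/n}*b$. Let $A_n,V_n$ be defined from $b_n$
by \eqref{eq:AV}. The \emph{renormalised equation} is
\begin{align}\label{eq:ren}
 \partial_tu^n=\tfrac12\partial_x^2u^n+F(u^n)+b_n(u^n)
 -\tfrac12(A_n'A_n'')(u^n)+\xi .
\end{align}

\subsection{Definition of a solution}

For $K\ge1$, let $\mathscr P_K$ be the set of pairs $(A,V)$, with $V$
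measurable, such that
\[
 \|A\|_{\cC^\theta}\le K,\qquad |y|/K-K\le V(y)\le K(1+|y|)^K .
\]
We say that $(A_n,V_n)\to(A,V)$ in $\mathscr P_K$ if all these pairs belong to
$\mathscr P_K$, $A_n\to A$ locally uniformly, and $V_n\to V$ weakly-$*$ in
$L_\infty$ of every bounded interval.

Given $(A,V)\in\mathscr P_K$, let $Y$ be the diffusion on $\R$ with generator
$\frac12e^{-2A}\partial(e^{2A}\partial)$ and scale function
$s(a)=\int_0^ae^{-2A}$. Let $q_t$ be its Feynman--Kac kernel,
\[
 \int\phi(m)q_t(a,m)\,dm
 =\EE_a\Bigl[\phi(Y_t)\exp\Bigl(-\int_0^tV(Y_r)\,dr\Bigr)\Bigr].
\]
The \emph{Gibbs measure} $\mu$ is the probability measure on $\X$ under which,
for $0\le x_1<\dots<x_r<1$, the vector $(u(x_1),\ldots,u(x_r))$ has density
\begin{align}\label{eq:gibbs}
 \frac1Z\prod_{i=1}^rq_{x_{i+1}-x_i}(y_i,y_{i+1}),
 \qquad Z:=\int q_1(y,y)\,dy ,
\end{align}
where $x_{r+1}:=x_1+1$ and $y_{r+1}:=y_1$. Its existence is checked in
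Lemma~\ref{lem:gibbs}. We set
\[
 \cE(f):=\frac12\int\|Df\|_{L_2(\T)}^2\,d\mu,\qquad f\in\mathscr C .
\]

\begin{definition}[Stationary solution]\label{def:solution}
Suppose that $\cE$ is closable in $L_2(\mu)$, and let $(P_t)$ be the semigroup
of its closure. A \emph{stationary solution} associated with $(A,V)$ is a Markov
process with continuous trajectories in $\X$, initial law $\mu$, and transition
semigroup $(P_t)$.
\end{definition}

The law of a stationary solution is unique by definition. We denote it by $\QQ$.
A \emph{weight} is a bounded continuous function $h:\X\to[0,\infty)$ which is
not identically zero. For a weight $h$, we put $\QQ^h:=h(u_0)\QQ/\mu(h)$. For
smooth coefficients, Definition~\ref{def:solution} gives the classical solution;
see Section~\ref{sec:smooth}.

\subsection{Main results}

\begin{theorem}\label{thm:main}
Let Assumptions~\ref{ass:b} and \ref{ass:F} hold, and let $(A,V)$ be given by
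\eqref{eq:AV}. Then $\cE$ is closable, and a stationary solution exists.

Let $(b_n)$ be any admissible approximation of $b$, and let $\mu_n$ be the Gibbs
measure of $(A_n,V_n)$, which is invariant for \eqref{eq:ren}. Then
$\mu_n\to\mu$ weakly. For every weight $h$, the solutions of \eqref{eq:ren} with
initial laws $h\mu_n/\mu_n(h)$ converge in law to $\QQ^h$ in
$C([0,\infty)\times\T)$.
\end{theorem}

The next theorem starts all the approximations from essentially the same
function. We write $L_{2,\rm loc}$ for $L_{2,\rm loc}([0,\infty)\times\T)$.

\begin{theorem}[Deterministic initial conditions]\label{thm:initial}
Let Assumption~\ref{ass:b} hold, and suppose that either $F$ satisfies
Assumption~\ref{ass:F} or $F=0$. There exist a set $\mathscr D\subset\X$ and
laws $(\QQ_\varphi)_{\varphi\in\mathscr D}$ on $L_{2,\rm loc}$, independent of
the approximation, with the following properties.
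\begin{enumerate}[label=(\roman*)]
 \item The set $\mathscr D$ is a dense $G_\delta$. For every $\varphi\in\X$, one
 has $\varphi+c\in\mathscr D$ for all but countably many constants $c$.
 \item Let $\varphi\in\mathscr D$ and $\varphi_n\to\varphi$ in $\X$. For every
 admissible approximation, the solutions of \eqref{eq:ren} started from
 $\varphi_n$ converge in law to $\QQ_\varphi$. The map
 $\varphi\mapsto\QQ_\varphi$ is continuous on $\mathscr D$, and
 $\|u-\varphi\|_{L_\infty([0,t]\times\T)}\to0$ in $\QQ_\varphi$-probability as
 $t\to0$.
 \item Under Assumption~\ref{ass:F}, $\mu(\mathscr D)=1$, and $\QQ_\varphi$ is a
 version of the conditional law of $\QQ$ given $u_0=\varphi$.
\end{enumerate}
\end{theorem}

We finally consider the equation without counterterm,
\begin{align}\label{eq:plain}
 \partial_tu^n=\tfrac12\partial_x^2u^n+F(u^n)+b_n(u^n)+\xi .
\end{align}

\begin{theorem}[The counterterm]\label{thm:counterterm}
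\leavevmode
\begin{enumerate}[label=(\roman*)]
 \item Restrict the admissible approximations to those which are bounded in
 $\cC^{\gamma'}$ for some $\gamma'>-2$, or are of the form $b_n=m_n'$ with
 $(m_n)$ bounded in $L_1(\R)$. Then Theorems~\ref{thm:main} and
 \ref{thm:initial} hold for \eqref{eq:plain}, with $V$ and $V_n$ replaced by
 $V-\frac12(A')^2$ and $V_n-\frac12(A_n')^2$. This covers $b=\kappa\delta_0'$
 for every $\kappa\in\R$.
 \item Let $F$ satisfy Assumption~\ref{ass:F}, and let $\zeta\in C_c^\infty(\R)$.
 There are $b_n\in C_c^\infty(\R)$, bounded in $\cC^{-2}$ and tending to zero in
 $\cC^\gamma$ for every $\gamma<-2$, such that, from every initial condition in
 $\X$, the solutions of \eqref{eq:plain} converge in law to the classical
 solution with drift $F+\frac14\zeta\zeta'$.
\end{enumerate}
\end{theorem}

\begin{remark}[Optimality]\label{rem:sharp}
Theorem~\ref{thm:main} is false for $\gamma=-3$. The drifts
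$b_n(y)=\frac14n^3\cos(ny)$ are bounded in $\cC^{-3}$ and tend to zero as
distributions, and $A_n(y)=\sin(ny)$ for large $n$. The scale and speed
densities $e^{\mp2A_n}$ both converge weakly to
$I=\frac1{2\pi}\int_0^{2\pi}e^{2\sin y}\,dy>1$. The diffusions therefore
converge to a Brownian motion of variance $I^{-2}$. Nash's and Aronson's
estimates hold uniformly in $n$, so the symmetrised kernels converge locally
uniformly. Hence $\mu_n$ converges to a measure under which $u$ has quadratic
variation $I^{-2}$ on $\T$, whereas this variation equals one when $b=0$.
\end{remark}

\begin{remark}
Changing $\varrho$ adds a smooth function to $A$. This changes the counterterm
by a convergent quantity, and is the usual freedom of a finite renormalisation.
\end{remark}

\section{Preliminaries}\label{sec:prelim}

In Sections~\ref{sec:prelim}--\ref{sec:stability}, $(A,V)$ is any pair in
$\mathscr P_K$. Unless indicated otherwise, constants depend only on $\theta$
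and $K$. Adding a constant to $V$ does not change $\mu$, so we add $K$ and
assume that $V(y)\ge|y|/K$. Recall that $e^{2A(a)}q_t(a,m)$ is symmetric in
$(a,m)$, because $Y$ is reversible with respect to $e^{2A(y)}dy$.

\subsection{Heat kernel estimates}

We need to compare $q_t$ with $g_t$ far into the tails. For this reason the
constant $c$ below must be arbitrarily close to one. We abbreviate $g_t(a-m)$ to
$g_t$.

\begin{lemma}\label{lem:kernel}
The kernel $q_t(a,m)$ is continuous, and continuously differentiable in $a$. For
every $c>1$ there exist $t_c,C_c>0$ such that, for $t\le t_c$,
\begin{align}\label{eq:kernel}
 q_t\le C_cg_{ct},\qquad
 |q_t-g_t|+\sqrt t\,|\partial_a(q_t-g_t)|
 \le C_ct^{\theta/2}(1+|a|+|m|)^Kg_{ct}.
\end{align}
For one value $c=c_0$, these bounds hold for all $t\le1$.
\end{lemma}

\begin{proof}
Let $p_t$ be the transition density of $Y$.

\smallskip
\emph{Step 1: parametrix.}
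The process $s(Y)$ is a driftless diffusion whose coefficient
$\sigma=s'\circ s^{-1}$ is $\theta$-H\"older and bounded above and below. By
Levi's parametrix construction \cite[Chapters~1 and 9]{Friedman}, its transition
density is $g_{\sigma(z')^2t}(z-z')+r_t(z,z')$, where $r_t$ and $\partial_zr_t$
are continuous and
\[
 |r_t|+\sqrt t\,|\partial_zr_t|\le Ct^{\theta/2}g_{Ct}(z-z'),\qquad t\le1 .
\]
In the original variables the leading term becomes $g_t(\eta)$, with
$\eta=(s(a)-s(m))/s'(m)$. Both $\eta/(a-m)$ and $\partial_a\eta$ are bounded
above and below, and differ from one by $O(|a-m|^\theta)$. Hence, for some
$c_0>1$,
\begin{align}\label{eq:levi}
 |p_t-g_t|+\sqrt t\,|\partial_a(p_t-g_t)|\le Ct^{\theta/2}g_{c_0t},
 \qquad t\le1 .
\end{align}

\smallskip
\emph{Step 2: improving the constant.}
Fix $a,m$ and $t\le1$. Put
\[
 N:=2+\lfloor|a-m|^2/t\rfloor,\qquad \tau:=t/N,\qquad
 \kappa:=(m-a)/t,\qquad \delta:=t^{\theta/2},
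\]
so that $\kappa^2\tau\le1$. We tilt a kernel over a time $r$ by multiplying it
by $e^{\kappa(y'-y)-\kappa^2r/2}$, where $(y,y')$ are its arguments. Tilting
commutes with composition. Let $e:=p_\tau-g_\tau$. By \eqref{eq:levi} and
$\kappa^2\tau\le1$, the tilts of $g_\tau$, $e$, $\partial_yg_\tau$, and
$\partial_ye$ have $L_1(dy')$ norms at most
\[
 1,\qquad C\delta,\qquad C\tau^{-1/2},\qquad C\delta\tau^{-1/2},
\]
uniformly in $y$. The tilts of $g_\tau$ and $e$ are bounded by $C\tau^{-1/2}$
and $C\delta\tau^{-1/2}$.

Expand $p_t=(g_\tau+e)^{*N}$. Use the supremum bound for the last factor and the
$L_1$ bounds for the others; the derivative $\partial_a$ falls on the first
factor. At the point $(a,m)$, the total tilt is $(2\pi t)^{-1/2}/g_t(a-m)$. We
obtain
\[
 |p_t-g_t|+\sqrt t\,|\partial_a(p_t-g_t)|
 \le CN\bigl((1+C\delta)^N-1\bigr)g_t
 \le C\delta N^2e^{C\delta N}g_t .
\]
If $C\delta\le\frac14(1-1/c)$, the right-hand side is at most
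$C_c\delta g_{ct}$. Thus \eqref{eq:levi} holds with $c$ in place of $c_0$ when
$t\le t_c$.

\smallskip
\emph{Step 3: the potential.}
We have $0\le q_t\le p_t$ and
\[
 q_t(a,m)=p_t(a,m)-\int_0^t\!\int p_r(a,z)V(z)q_{t-r}(z,m)\,dz\,dr .
\]
By the preceding steps, $p_r+\sqrt r\,|\partial_ap_r|\le C_cg_{cr}$. Moreover,
\[
 \int g_{cr}(a-z)(1+|z|)^Kg_{c(t-r)}(z-m)\,dz
 \le C_c(1+|a|+|m|)^Kg_{ct}(a-m).
\]
Therefore
$|q_t-p_t|+\sqrt t\,|\partial_a(q_t-p_t)|\le C_ct(1+|a|+|m|)^Kg_{ct}$. The same
bounds give the stated regularity by dominated convergence.
\end{proof}

\subsection{The Gibbs measure}

Let $\ell_j:=2^{-j}$ and $\Gamma_j:=\ell_j\Z/\Z\subset\T$. We denote by $\rho_j$
the density \eqref{eq:gibbs} of $u|_{\Gamma_j}$ on $\R^{\Gamma_j}$.

\begin{lemma}\label{lem:gibbs}
\leavevmode
\begin{enumerate}[label=(\roman*)]
 \item The measure $\mu$ exists and is invariant under rotations of $\T$. For
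 $r>0$,
 \begin{align}\label{eq:tails}
  \mu\bigl(|u(x)|>r\bigr)\le Ce^{-r/C},\qquad
  \mu\bigl(|u(x)-u(x')|>r|x-x'|^{1/2}\bigr)\le Ce^{-r^2/C}.
 \end{align}
 In particular, $\int\|u\|_{C^{1/4}(\T)}\,d\mu\le C$.
 \item The densities $\rho_j$ are continuous and positive, and $\mu$ has full
 support in $\X$.
 \item If $(A_n,V_n)\to(A,V)$ in $\mathscr P_K$, then $\mu_n\to\mu$ weakly, and
 the densities $\rho_j^n$ converge to $\rho_j$ locally uniformly for each $j$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By \eqref{eq:kernel}, for every $M$ there is $t(M)>0$ such that
\begin{align}\label{eq:lower}
 q_t(a,m)\ge\tfrac12g_t(a-m)
 \qquad\text{if } t\le t(M),\quad |a|,|m|\le M,\quad|a-m|\le\sqrt t .
\end{align}
The Chapman--Kolmogorov equation then gives $q_t>0$ and $Z\ge1/C$. For
$t\in[\frac12,1]$, Jensen's inequality and \eqref{eq:levi} give
\[
 q_t(a,m)\le C\,\EE_a\exp\Bigl(-\int_0^{1/4}V(Y_r)\,dr\Bigr)
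 \le C\int_0^{1/4}\EE_ae^{-|Y_r|/(4K)}\,dr\le Ce^{-|a|/(4K)} .
\]
By symmetry, the same bound holds for $q_t(m,a)$. Thus $Z<\infty$, and the
densities \eqref{eq:gibbs} form a consistent, rotation-invariant family. For
$|x-x'|\le\frac12$, the two-point density is at most
$Cg_{c_0|x-x'|}(a-m)e^{-|a|/(4K)}$. This proves \eqref{eq:tails}, and
Kolmogorov's criterion gives the remaining claims.

(ii) The first claim is now clear. Let $\varphi$ be Lipschitz and let $j$ be
large. The event that $|u-\varphi|\le\ell_j$ on $\Gamma_j$ has positive measure.
Given the grid values in this event, the pieces of $u$ between grid points are
independent bridges. By \eqref{eq:kernel} and \eqref{eq:lower}, their two-point
densities are bounded by a constant times those of a Brownian bridge of variance
$c_0$. By Kolmogorov's criterion, each piece has oscillation at most
$C\ell_j^{1/2}$ with probability at least $\frac12$. Hence every ball around
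$\varphi$ has positive measure.

(iii) Write $Y_t=s^{-1}(B_{\tau(t)})$, where $B$ is a Brownian motion started at
$s(a)$, with local times $L$, and $\tau$ is the inverse of
$r\mapsto\int_0^re^{4A(s^{-1}(B_{r'}))}dr'$. The occupation density of $Y$ on
$[0,t]$ is $y\mapsto e^{2A(y)}L_{\tau(t)}^{s(y)}$. Build all the $Y^n$ from the
same Brownian increments. Then, almost surely, the paths and the occupation
densities converge uniformly, and so
$\int_0^tV_n(Y_r^n)\,dr\to\int_0^tV(Y_r)\,dr$. It follows that
$q_t^n(a,\cdot)\to q_t(a,\cdot)$ weakly. The symmetric kernels
$q_t^n(a,m)e^{-2A_n(m)}$ are locally equi-Lipschitz by \eqref{eq:kernel}, so the
convergence is locally uniform. The constants $Z_n$ converge by dominated
convergence, and \eqref{eq:tails} gives tightness.
\end{proof}

\subsection{Smooth equations}\label{sec:smooth}

We call $(A,V)\in\mathscr P_K$ \emph{smooth} if $A\in C_b^\infty$,
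$V\in C^\infty$, $V'$ has polynomial growth, and $V''$ is bounded below. The
associated equation is
\begin{align}\label{eq:smooth}
 \partial_tu=\tfrac12\partial_x^2u+\beta(u)+\xi,\qquad
 \beta:=-\tfrac14A'''-\tfrac12A'A''-\tfrac12V' .
\end{align}
Put $U:=\frac12(A''+(A')^2)+V$, so that $\beta=-\frac12U'$. Conjugation by $e^A$
turns $\frac12\partial^2+A'\partial-V$ into $\frac12\partial^2-U$, and the
conjugating factors cancel in \eqref{eq:gibbs}. Thus $\mu$ is proportional to
$\exp(-\int_\T U(u))$ times the Brownian loop measure.

We use the following classical facts. Equation \eqref{eq:smooth} has a unique
global solution for each initial condition in $\X$, and this solution depends
continuously on the initial condition. Solutions driven by the same noise
preserve the order of their initial conditions. The measure $\mu$ is reversible
\cite{Funaki,HSV}, and the Dirichlet form of the solution is the closure of
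$\cE$. For the last fact, the diffusion associated with the closure is a weak
solution of \eqref{eq:smooth} by \cite{AR}, and such solutions are unique because
$\beta'$ is bounded above.

\begin{lemma}\label{lem:tight}
If $(A,V)$ is smooth and $u$ solves \eqref{eq:smooth} with initial law $\mu$,
then, for $p<\infty$ and $|t-t'|\le1$,
\[
 \|u_t(x)\|_{L_p}\le C_p,\qquad
 \|u_t(x)-u_{t'}(x')\|_{L_p}\le C_p\bigl(|t-t'|^{1/4}+|x-x'|^{1/2}\bigr).
\]
\end{lemma}

\begin{proof}
By \eqref{eq:tails}, only time increments need to be considered. For $t'<t$ and
$h\in C^\infty(\T)$, the variable
\[
 M(u):=\langle u_t-u_{t'},h\rangle
 -\int_{t'}^t\bigl(\tfrac12\langle u_r,h''\rangle
 +\langle\beta(u_r),h\rangle\bigr)\,dr
\]
is a centred Gaussian with variance $(t-t')\|h\|_{L_2}^2$. The reversed path
$\hat u_r=u_{t+t'-r}$ has the same law on $[t',t]$, and
$M(u)-M(\hat u)=2\langle u_t-u_{t'},h\rangle$. Take for $h$ a bump of mass one
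and width $(t-t')^{1/2}$ around $x$. Then both this increment and
$u_r(x)-\langle u_r,h\rangle$ are $O((t-t')^{1/4})$ in $L_p$.
\end{proof}

\section{Conditioning on a grid}\label{sec:grid}

Let $\sE_j$ be the conditional expectation under $\mu$ given $u|_{\Gamma_j}$. We
identify functions on $\R^{\Gamma_j}$ with functions of $u$. For
$v\in\R^{\Gamma_j}$ and $\phi:\R^{\Gamma_j}\to\R$, set
\[
 |v|_j^2:=\ell_j\sum_{x\in\Gamma_j}v(x)^2,\qquad
 D_j\phi(x):=\frac1{\ell_j}\frac{\partial\phi}{\partial u(x)} .
\]
The symbol $\|\cdot\|$ denotes the $L_2(\mu)$ norm of functions with values in
$\R$, in $L_2(\T)$, or in $(\R^{\Gamma_j},|\cdot|_j)$. For $x\in\Gamma_j$, define
\begin{align*}
 H_jv(x)&:=\frac1{\ell_j}\int_\T\Bigl(1-\frac{|x'-x|}{\ell_j}\Bigr)_+v(x')\,dx',
 &&v\in L_2(\T),\\
 S_jv(x)&:=\tfrac12v(x)+\tfrac14v(x+\ell_{j+1})+\tfrac14v(x-\ell_{j+1}),
 &&v\in\R^{\Gamma_{j+1}}.
\end{align*}
Then $H_j=S_jH_{j+1}$. By Jensen's inequality, $H_j$ and $S_j$ are contractions.
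Moreover, $|H_jv|_j\to\|v\|_{L_2}$ as $j\to\infty$.

We also need cutoffs. Fix a smooth $\chi:\R\to[0,1]$, supported in $[-2,2]$,
with $\{\chi=1\}=[-1,1]$. For $\Lambda\ge4$, put
\[
 \chi_j(u):=\prod_{x\in\Gamma_j}
 \chi\Bigl(\frac{u(x+\ell_j)-u(x)}{\Lambda\sqrt{j\ell_j}}\Bigr)
 \chi\Bigl(\frac{u(x)}{\Lambda j}\Bigr),
 \qquad
 \bar\chi_j:=\prod_{i\ge j}\chi_i .
\]
Let $\cT_j\subset\R^{\Gamma_j}$ be the compact set on which all the arguments of
$\chi$ in this product lie in $[-2,2]$. The gradient of $\chi_j$ vanishes where
$\chi_j=1$, and $|D_j\chi_j|_j\le C\ell_j^{-3/2}$. By \eqref{eq:tails}, we can
therefore fix $\Lambda=\Lambda(\theta,K)$ so large that
\begin{align}\label{eq:cutoff}
 \mu(\bar\chi_j\ne1)\le C\ell_j^{10},\qquad \|D_j\chi_j\|\le C\ell_j .
\end{align}

The aim of this section is the following estimate.

\begin{proposition}[Commutation estimate]\label{prop:comm}
There exist $j_0$ and $C$ such that the following holds. For $j\ge j_0$ and
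$f\in\mathscr C$, the function $\Pi_jf:=\sE_j[\bar\chi_jf]$ belongs to
$W^{1,2}(\R^{\Gamma_j})$, is supported in $\cT_j$, and satisfies
\begin{align}\label{eq:comm}
 \bigl\|D_j\Pi_jf-H_j\sE_j[\bar\chi_jDf]\bigr\|
 \le C\ell_j^{\theta/4}\bigl(\|Df\|+\|f\|_\infty\bigr).
\end{align}
\end{proposition}

\subsection{The motion of a midpoint}

Given $u|_{\Gamma_{i-1}}$, the values of $u$ on $\Gamma_i\setminus\Gamma_{i-1}$
are independent. By \eqref{eq:gibbs} and the symmetry of $q$, a midpoint whose
neighbours take the values $a$ and $a'$ has density
\[
 \nu(m)=\nu_{a,a'}(m)\propto q_{\ell_i}(a,m)\,q_{\ell_i}(a',m)\,e^{-2A(m)} .
\]
This density is symmetric and continuously differentiable in $(a,a')$. The speed
of its quantiles when $a$ is moved is
\[
 \sv_i(a,a',m):=-\frac1{\nu(m)}\int_{-\infty}^m\partial_a\nu(m')\,dm' .
\]
For $\phi\in C_c^1(\R)$, integration by parts gives
\begin{align}\label{eq:ibp}
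 \partial_a\int\phi\,\nu\,dm=\int\phi'\,\sv_i\,\nu\,dm .
\end{align}

\begin{lemma}\label{lem:midpoint}
There exists $j_0$ such that, for $i\ge j_0$,
\[
 |\sv_i(a,a',m)-\tfrac12|\le\ell_i^{\theta/4}
\]
whenever $|a|,|a'|\le2\Lambda i$ and
$|a-m|,|a'-m|\le2\Lambda\sqrt{i\ell_i}$.
\end{lemma}

\begin{proof}
Write $\ell=\ell_i$, and choose $c>1$ such that
$e^{8(1-1/c)\Lambda^2}\le2^{\theta/8}$. Put
\[
 \bar a:=\frac{a+a'}2,\qquad d:=\frac{a-a'}{2\sqrt\ell},\qquad
 z=z(m'):=\frac{m'-\bar a}{\sqrt\ell}.
\]
The assumptions give $|d|,|z(m)|\le2\Lambda\sqrt i$. We compare
\[
 w(m'):=q_\ell(a,m')q_\ell(a',m')e^{2A_0-2A(m')}
\]
with
\[
 w_0(m'):=g_\ell(a-m')g_\ell(a'-m')=(2\pi\ell)^{-1}e^{-d^2-z^2}.
\]
Here $A_0:=A(\bar a)$ is a normalising constant, which is kept fixed when we
differentiate in $a$. We have $|e^{2A_0-2A(m')}-1|\le C\ell^{\theta/2}|z|^\theta$
and $1+|a|+|a'|+|m'|\le Ci(1+|z|)$. Apply \eqref{eq:kernel} with a constant in
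$(1,c)$, and absorb the powers of $|z|$ into the exponential. For large $i$ and
all $m'\in\R$, this gives
\[
 |w-w_0|+\sqrt\ell\,|\partial_a(w-w_0)|
 \le C\ell^{\theta/2}i^{2K}\ell^{-1}e^{-(d^2+z^2)/c}.
\]

Let $W$ and $W_0=(4\pi\ell)^{-1/2}e^{-d^2}$ be the integrals of $w$ and $w_0$,
and set $\eta:=\ell^{\theta/2}i^{2K+1}e^{(1-1/c)d^2}$. By the choice of $c$,
\begin{align}\label{eq:eta}
 \eta\,e^{(1-1/c)z(m)^2}\le i^{2K+1}\ell^{3\theta/8}.
\end{align}
Integrating the preceding bound gives
$|W-W_0|+\sqrt\ell\,|\partial_a(W-W_0)|\le C\eta W_0/i$. We also have
$\sqrt\ell\,|\partial_aW_0|=|d|W_0$ and $\sqrt\ell\,|\partial_aw_0|=|d-z|w_0$.
Hence $\nu=w/W$ and $\nu_0=w_0/W_0=(\pi\ell)^{-1/2}e^{-z^2}$ satisfy
\begin{align}\label{eq:nu}
 |\nu-\nu_0|+\sqrt\ell\,|\partial_a(\nu-\nu_0)|
 \le C\eta\,\ell^{-1/2}e^{-z^2/c}\qquad\text{on }\R .
\end{align}

Since $\nu_0$ is a Gaussian density with mean $\bar a$, we have
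$\int_{-\infty}^m\partial_a\nu_0=-\frac12\nu_0(m)$. Therefore
\[
 \sv_i(a,a',m)-\frac12
 =\frac1{\nu(m)}\Bigl(\frac{\nu_0(m)-\nu(m)}2
 -\int_{-\infty}^m\partial_a(\nu-\nu_0)\,dm'\Bigr).
\]
The integral of $\partial_a(\nu-\nu_0)$ over $\R$ vanishes, so we may integrate
over the half-line which does not contain $\bar a$. By \eqref{eq:nu}, the
bracket is then at most $C\eta e^{(1-1/c)z(m)^2}\nu_0(m)$. By \eqref{eq:eta} and
\eqref{eq:nu}, $\nu(m)\ge\frac12\nu_0(m)$ for large $i$. Thus
$|\sv_i-\frac12|\le Ci^{2K+1}\ell^{3\theta/8}$, which is at most
$\ell^{\theta/4}$ for large $i$.
\end{proof}

\subsection{Proof of the commutation estimate}

\begin{proof}[Proof of Proposition~\ref{prop:comm}]
\emph{Step 1: one scale.}
Let $i\ge j_0$, and let $\phi\in C^1(\R^{\Gamma_{i+1}})$ be supported in
$\cT_{i+1}$. Then $\sE_i\phi$ is of class $C^1$. For $x\in\Gamma_i$, the variable
$u(x)$ enters $\sE_i\phi$ directly and through the laws of the two midpoints
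$x^\pm=x\pm\ell_{i+1}$. By \eqref{eq:ibp} and $\ell_{i+1}/\ell_i=\frac12$,
\[
 D_i\sE_i\phi(x)=\frac12\,\sE_i\Bigl[D_{i+1}\phi(x)
 +\sum_\pm\sv_{i+1}\bigl(u(x),u(x\pm\ell_i),u(x^\pm)\bigr)
 D_{i+1}\phi(x^\pm)\Bigr].
\]
Lemma~\ref{lem:midpoint} applies on the support of $\phi$. Replacing
$\sv_{i+1}$ by $\frac12$ produces the operator $S_i$, and so
\[
 \bigl\|D_i\sE_i\phi-S_i\sE_iD_{i+1}\phi\bigr\|
 \le C\ell_i^{\theta/4}\|D_{i+1}\phi\| .
\]
Together with \eqref{eq:cutoff}, this gives
\begin{align}\label{eq:onestep}
 \bigl\|D_i(\chi_i\sE_i\phi)-\chi_iS_i\sE_iD_{i+1}\phi\bigr\|
 \le C\ell_i^{\theta/4}\bigl(\|D_{i+1}\phi\|+\|\phi\|_\infty\bigr).
\end{align}

\smallskip
\emph{Step 2: iteration.}
Let $J>j$. Let $f^J$ be obtained from $f$ by replacing each
$\langle u,h_r\rangle$ with its Riemann sum on $\Gamma_J$. As $J\to\infty$, we
have $f^J\to f$ and $|D_Jf^J-H_JDf|_J\to0$, pointwise and boundedly. Define
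\[
 \phi_J:=\chi_Jf^J,\qquad \phi_i:=\chi_i\sE_i\phi_{i+1},\quad j\le i<J .
\]
Each $\phi_i$ is of class $C^1$, is supported in $\cT_i$, and is bounded by
$\|f\|_\infty$. By \eqref{eq:cutoff},
$\eps_J:=\|D_J\phi_J-\chi_JH_JDf\|\to0$.

Put $N_i:=\|D_i\phi_i\|+\|f\|_\infty$. Since $S_i$ is a contraction,
\eqref{eq:onestep} gives $N_i\le(1+C\ell_i^{\theta/4})N_{i+1}$. The product of
these factors converges, because $\theta>0$. Hence
$N_i\le C(\|Df\|+\|f\|_\infty+\eps_J)$ for all $i$. We now iterate
\eqref{eq:onestep}, using the tower property and $S_j\cdots S_{J-1}H_J=H_j$:
\[
 \bigl\|D_j\phi_j-H_j\sE_j[\chi_j\cdots\chi_JDf]\bigr\|
 \le\eps_J+C\ell_j^{\theta/4}\bigl(\|Df\|+\|f\|_\infty+\eps_J\bigr).
\]

\smallskip
\emph{Step 3: conclusion.}
As $J\to\infty$, $\phi_j=\sE_j[\chi_j\cdots\chi_Jf^J]$ converges to $\Pi_jf$ in
$L_2(\mu)$. The density $\rho_j$ is bounded above and below on $\cT_j$, so these
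functions are bounded in $W^{1,2}(\R^{\Gamma_j})$. Thus $\Pi_jf\in W^{1,2}$, and
the gradients converge weakly. Lower semicontinuity of the norm gives
\eqref{eq:comm}.
\end{proof}

\section{Stability estimates}\label{sec:stability}

We first show that the Dirichlet form exists, and then that its resolvent is
almost determined by one finite-dimensional marginal.

\subsection{Closability and lifting}

\begin{proposition}\label{prop:closable}
The form $\cE$ is closable in $L_2(\mu)$.
\end{proposition}

\begin{proof}
Let $f_r\in\mathscr C$ satisfy $f_r\to0$ and $Df_r\to G$ in $L_2(\mu)$. We must
show that $G=0$. Replacing $f_r$ by $\arctan f_r$ changes neither limit, so we
may assume that $|f_r|\le2$. Fix $j\ge j_0$. Then $\Pi_jf_r\to0$ in $L_2(\mu)$,
and, by \eqref{eq:comm}, this sequence is bounded in $W^{1,2}$ with support in
$\cT_j$. Hence $D_j\Pi_jf_r\to0$ weakly, and \eqref{eq:comm} yields
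\[
 \bigl\|H_j\sE_j[\bar\chi_jG]\bigr\|\le C\ell_j^{\theta/4}(\|G\|+2).
\]
By martingale convergence and \eqref{eq:cutoff}, $\sE_j[\bar\chi_jG]\to G$ as
$j\to\infty$. The left-hand side therefore tends to $\|G\|$, and $G=0$.
\end{proof}

We denote the closure again by $\cE$. Smooth contractions operate on
$\mathscr C$, so it is a Dirichlet form. Its semigroup $(P_t)$ and resolvent
$(R_\lambda)$ are Markovian.

Let $\tau_ru:=u(\cdot+r)$. For a function $\phi$ on $\R^{\Gamma_j}$, define its
lift
\[
 L_j\phi(u):=\frac1{\ell_j}\int_0^{\ell_j}
 \phi\bigl(\tau_ru|_{\Gamma_j}\bigr)\,dr .
\]

\begin{lemma}[Lifting]\label{lem:lift}
If $\phi\in W^{1,2}(\R^{\Gamma_j})$ has compact support, then $L_j\phi$ belongs
to the domain of $\cE$, and
\[
 \|L_j\phi\|\le\|\phi\|,\qquad \cE(L_j\phi)=\tfrac12\|D_j\phi\|^2 .
\]
\end{lemma}

\begin{proof}
The first bound follows from rotation invariance. Suppose that
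$\phi\in C_c^\infty$. Every point of $\T$ can be written uniquely as $x+r$ with
$x\in\Gamma_j$ and $r\in[0,\ell_j)$. The functional $L_j\phi$ is differentiable
on $\X$, and its derivative is represented by the function
\[
 DL_j\phi(u)(x+r)=D_j\phi\bigl(\tau_ru|_{\Gamma_j}\bigr)(x).
\]
This defines a bounded continuous map from $\X$ to $L_2(\T)$. By rotation
invariance, $\|DL_j\phi\|=\|D_j\phi\|$. If $\sigma_N$ denotes the Fej\'er mean,
then $L_j\phi\circ\sigma_N\in\mathscr C$. These functions and their gradients
converge pointwise and boundedly to $L_j\phi$ and $DL_j\phi$. This proves the
lemma for smooth $\phi$. The general case follows by mollification, since
$\rho_j$ is locally bounded.
\end{proof}

\subsection{Comparison of resolvents}

Consider a second pair in $\mathscr P_K$. In this subsection, a tilde marks the
objects associated with it. The cutoffs are the same for both pairs. Set
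\[
 \delta_j:=\sup_{\cT_j}\Bigl(\Bigl|\frac{\tilde\rho_j}{\rho_j}-1\Bigr|
 +\Bigl|\frac{\rho_j}{\tilde\rho_j}-1\Bigr|\Bigr).
\]

\begin{proposition}[Stability]\label{prop:resolvent}
Let $\lambda>0$, and let $G:\X\to[-1,1]$ be $1$-Lipschitz. For $j\ge j_0$,
\[
 \bigl|\langle G,R_\lambda G\rangle_\mu
 -\langle G,\tilde R_\lambda G\rangle_{\tilde\mu}\bigr|
 \le C_\lambda\bigl(\ell_j^{\theta/4}+\delta_j\bigr).
\]
\end{proposition}

\begin{proof}
We use the variational formula
\[
 \langle G,R_\lambda G\rangle_\mu=\sup_f\mathcal J(f),\qquad
 \mathcal J(f):=2\langle f,G\rangle_\mu-\lambda\|f\|^2-\cE(f),
\]
where $f$ ranges over the domain of $\cE$. The maximiser $R_\lambda G$ is bounded
by $1/\lambda$. By density and smooth truncation, it suffices to consider
$f\in\mathscr C$ with $|f|\le2/\lambda$. Since $\mathcal J(0)=0$, we may also
assume that $\cE(f)\le4/\lambda$.

Fix such an $f$ and put $\phi:=\Pi_jf$, where $\Pi_j$ is taken with respect to
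$\mu$. We test $\tilde{\mathcal J}$ with $L_j\phi$. Since $\phi$ is supported in
$\cT_j$, Lemma~\ref{lem:lift} for $\tilde\mu$ and \eqref{eq:comm} for $\mu$ give
\begin{align*}
 \tilde\cE(L_j\phi)&\le\tfrac12(1+\delta_j)\|D_j\phi\|^2
 \le(1+\delta_j)\bigl(\cE(f)+C_\lambda\ell_j^{\theta/4}\bigr),\\
 \|L_j\phi\|_{L_2(\tilde\mu)}^2&\le(1+\delta_j)\|f\|^2 .
\end{align*}
For the linear term, let $G_j(u)$ be the value of $G$ at the piecewise linear
interpolation of $u|_{\Gamma_j}$. For $r\in[0,\ell_j]$, we have
$|G(\tau_{-r}u)-G_j(u)|\le C\ell_j^{1/4}\|u\|_{C^{1/4}}$. Using rotation
invariance and Lemma~\ref{lem:gibbs}(i), we find
\[
 \langle L_j\phi,G\rangle_{\tilde\mu}
 =\langle\phi,G_j\rangle_{\tilde\mu}+O(\ell_j^{1/4})
 =\langle\phi,G_j\rangle_\mu+O(\ell_j^{1/4}+\delta_j).
\]
Moreover, by \eqref{eq:cutoff},
$\langle\phi,G_j\rangle_\mu=\langle\bar\chi_jf,G_j\rangle_\mu
=\langle f,G\rangle_\mu+O(\ell_j^{1/4})$. Altogether,
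\[
 \tilde{\mathcal J}(L_j\phi)\ge\mathcal J(f)
 -C_\lambda\bigl(\ell_j^{\theta/4}+\delta_j\bigr).
\]
Take the supremum over $f$, and then exchange the two pairs.
\end{proof}

\section{Proof of the main theorems}\label{sec:proofs}

In Sections~\ref{sec:p1}--\ref{sec:p3}, we fix smooth pairs
$(A_n,V_n)\to(A,V)$ in $\mathscr P_K$. We prove the conclusions of
Theorems~\ref{thm:main} and \ref{thm:initial} for the corresponding equations
\eqref{eq:smooth}. The theorems are deduced in Section~\ref{sec:p4}.

\subsection{Convergence from equilibrium}\label{sec:p1}

By Lemma~\ref{lem:gibbs}(iii), $\mu_n\to\mu$. Moreover, the quantity $\delta_j$
associated with $(\mu,\mu_n)$ tends to zero for each $j$. Let $n\to\infty$ and
then $j\to\infty$ in Proposition~\ref{prop:resolvent}. We obtain
\[
 \langle G,R_\lambda^nG\rangle_{\mu_n}\longrightarrow
 \langle G,R_\lambda G\rangle_\mu
\]
for all $\lambda>0$ and all bounded Lipschitz $G$. These are the Stieltjes
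transforms of the spectral measures of $G$, whose masses are bounded. The
functions $r\mapsto(\lambda+r)^{-1}$ span a dense subspace of $C_0([0,\infty))$,
and this space contains $r\mapsto e^{-tr}$ for $t>0$. By polarisation,
\[
 \langle G',P_t^nG\rangle_{\mu_n}\longrightarrow\langle G',P_tG\rangle_\mu
\]
for bounded Lipschitz $G,G'$. Expanding the square and using
$\|P_t^nG\|_{L_2(\mu_n)}^2=\langle G,P_{2t}^nG\rangle_{\mu_n}$, we deduce that
\begin{align}\label{eq:strong}
 \|P_t^nG-G'\|_{L_2(\mu_n)}\longrightarrow\|P_tG-G'\|_{L_2(\mu)} .
\end{align}

Let $u^n$ be the solution with initial law $\mu_n$. We claim that, for bounded
Lipschitz $G_0,\ldots,G_r$ and $0=t_0<\dots<t_r$,
\begin{align}\label{eq:fdd}
 \EE\prod_{i=0}^rG_i(u^n_{t_i})\longrightarrow
 \int G_0\,P_{t_1}\bigl(G_1P_{t_2-t_1}(\cdots P_{t_r-t_{r-1}}G_r)\bigr)\,d\mu .
\end{align}
For $r=0$, this is the convergence of $\mu_n$. For $r\ge1$, use the Markov
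property at time $t_{r-1}$, and choose a bounded Lipschitz $G'$ within $\eps$ of
$P_{t_r-t_{r-1}}G_r$ in $L_2(\mu)$. By stationarity and \eqref{eq:strong},
replacing $P^n_{t_r-t_{r-1}}G_r$ and $P_{t_r-t_{r-1}}G_r$ by $G'$ changes both
sides by $O(\eps)$ in the limit. The claim follows by induction.

By Lemma~\ref{lem:tight}, the laws of $u^n$ are tight in
$C([0,\infty)\times\T)$. By \eqref{eq:fdd}, every limit point is a stationary
solution. Thus a stationary solution exists, and $u^n$ converges in law to
$\QQ$. Every weight satisfies $\mu(h)>0$, since $\mu$ has full support.
Multiplying by the bounded continuous functional $h(u_0)$ shows that the
solutions with initial laws $h\mu_n/\mu_n(h)$ converge in law to $\QQ^h$.

\subsection{Deterministic initial conditions}\label{sec:p2}

Consider the bounded increasing functional
\[
 \Theta(u):=\int_0^\infty\!\!\int_\T e^{-t}\arctan u_t(x)\,dx\,dt .
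\]
Let $\mathscr H^+(\varphi)$ be the set of weights which vanish outside
$\{\psi\ge\varphi+\eps\}$ for some $\eps>0$. Define $\mathscr H^-(\varphi)$ in
the same way with $\{\psi\le\varphi-\eps\}$. Set
\[
 \Theta^+(\varphi):=\inf_{h\in\mathscr H^+(\varphi)}\QQ^h[\Theta],\qquad
 \Theta^-(\varphi):=\sup_{h\in\mathscr H^-(\varphi)}\QQ^h[\Theta],\qquad
 \mathscr D:=\{\Theta^+=\Theta^-\}.
\]
These objects depend only on the limiting pair.

Let $\varphi_n\to\varphi$ in $\X$, and let $u^n$ now be the solution started from
$\varphi_n$. For $h^\pm\in\mathscr H^\pm(\varphi)$, let $v^{n,\pm}$ be solutions
driven by the same noise, with initial laws $h^\pm\mu_n/\mu_n(h^\pm)$. For large
$n$, the comparison principle gives
\begin{align}\label{eq:sandwich}
 v^{n,-}\le u^n\le v^{n,+}.
\end{align}
By Section~\ref{sec:p1}, $v^{n,\pm}$ converges in law to $\QQ^{h^\pm}$. It follows
that $\Theta^-\le\Theta^+$. It also follows that, for every $\varphi\in\X$ and
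$T<\infty$,
\begin{align}\label{eq:supbound}
 \text{the variables }\sup_{[0,T]\times\T}|u^n|
 \text{ are bounded in probability.}
\end{align}

\smallskip
\emph{The set $\mathscr D$.}
Let $c<c'$. There is a weight in
$\mathscr H^+(\varphi+c)\cap\mathscr H^-(\varphi+c')$, so
$\Theta^+(\varphi+c)\le\Theta^-(\varphi+c')$. The intervals
$(\Theta^-(\varphi+c),\Theta^+(\varphi+c))$, $c\in\R$, are therefore disjoint,
and only countably many are non-empty. A weight in $\mathscr H^\pm(\varphi)$ also
belongs to $\mathscr H^\pm(\varphi')$ for $\varphi'$ near $\varphi$. Hence
$\Theta^+-\Theta^-$ is upper semicontinuous, and $\mathscr D$ is a $G_\delta$.
This proves part (i) of Theorem~\ref{thm:initial}.

\smallskip
\emph{Convergence.}
Let $\varphi\in\mathscr D$ and $\eps>0$. Choose $h^\pm$ with
$\QQ^{h^+}[\Theta]-\QQ^{h^-}[\Theta]<\eps$. By \eqref{eq:sandwich},
\[
 \limsup_{n\to\infty}\EE\int_0^\infty\!\!\int_\T
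 e^{-t}\,|\arctan v^{n,+}-\arctan u^n|\,dx\,dt\le\eps .
\]
Given $T$ and $\eta>0$, use \eqref{eq:supbound} to choose $M$ such that
$|u^n|\le M$ on $[0,T]\times\T$ with probability at least $1-\eta$. If $\eps$ is
small enough, then, for large $n$, the Prokhorov distance in
$L_2([0,T]\times\T)$ between the laws of $u^n$ and
$(-M)\vee v^{n,+}\wedge M$ is at most $2\eta$. The latter laws converge. Hence
the laws of $u^n$ form a Cauchy sequence, and we call the limit $\QQ_\varphi$.

Interlacing two approximating sequences shows that $\QQ_\varphi$ depends only on
$\varphi$ and $(A,V)$. Since the convergence holds for every sequence
$\varphi_n\to\varphi$, a diagonal argument shows that $\QQ_\varphi$ is continuous
on $\mathscr D$. Finally, take $h^\pm$ supported within distance $\eps$ of
$\varphi$. By \eqref{eq:sandwich} and the tightness of $v^{n,\pm}$, the
probability that $\|u^n-\varphi\|_{L_\infty([0,t]\times\T)}>2\eps$ tends to zero
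as $t\to0$, uniformly in large $n$. This event is open in $L_{2,\rm loc}$, so the
bound passes to the limit. Part (ii) follows.

\subsection{The exceptional set is negligible}\label{sec:p3}

Let $\bar\Theta(\psi):=\QQ[\Theta\mid u_0=\psi]$. For each $\varphi$, the
definition of $\Theta^+$ gives $\bar\Theta\ge\Theta^+(\varphi)$ almost everywhere
on $\{\psi>\varphi\}$. The functions $\Theta^\pm$ are increasing and $\X$ is
separable. Hence, for $\mu$-almost every $\psi$,
\begin{align}\label{eq:order}
 \Theta^+(\varphi)\le\bar\Theta(\psi)\le\Theta^-(\varphi')
 \qquad\text{whenever }\varphi<\psi<\varphi' .
\end{align}
We now construct strictly ordered paths whose laws are close to $\mu$.

Fix $j\ge j_0$ so large that the products
$\prod_{i>j}(1\pm2\ell_i^{\theta/4})$ and their partial products lie in
$[\frac12,2]$. Let $y$ have density $\rho_j$. For $c\in\R$, construct a path
$u^c$ as follows. Put $u^c=y+c$ on $\Gamma_j$. Then sample the successive
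midpoints by applying their conditional quantile functions to independent
uniform variables, using the same variables for all $c$. The law of $u^c$ has
density $\rho_j(\cdot-c)/\rho_j$ with respect to $\mu$. Choose $\bar c\in(0,1)$
so small that, for $|c|\le\bar c$, this law is within $\ell_j$ of $\mu$ in total
variation, and $\rho_j\le2\rho_j(\cdot+c)$ on $\cT_j$.

Let $E$ be the event that $y\in\cT_j$ and that $\chi_i(u^c)=1$ for all $i>j$ and
all $c\in\ell_i\Z\cap[-\bar c,\bar c]$. By \eqref{eq:cutoff} and a union bound,
the complement of $E$ has probability at most $C\ell_j^9$. We claim that, on $E$,
\begin{align}\label{eq:speed}
 \prod_{j<r\le i}(1-2\ell_r^{\theta/4})\le\partial_cu^c(x)
 \le\prod_{j<r\le i}(1+2\ell_r^{\theta/4}),
 \qquad x\in\Gamma_i,\quad|c|\le\bar c .
\end{align}
This is clear for $i=j$. Suppose that it holds for $i-1$. A midpoint
$m=u^c(x)$, $x\in\Gamma_i\setminus\Gamma_{i-1}$, with neighbours $a$ and $a'$,
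satisfies
\[
 \partial_cm=\sv_i(a,a',m)\,\partial_ca+\sv_i(a',a,m)\,\partial_ca' .
\]
By Lemma~\ref{lem:midpoint}, \eqref{eq:speed} holds at level $i$ as long as
$u^c|_{\Gamma_i}\in\cT_i$. Every $c\in[-\bar c,\bar c]$ is within $\ell_i$ of a
parameter at which $\chi_i(u^c)=1$. Over this distance the coordinates move by at
most $2\ell_i$, which is too little to reach the boundary of $\cT_i$. This proves
the claim.

Consequently, $u^{-\bar c}<u^0<u^{\bar c}$ on $E$. By \eqref{eq:order},
\[
 \mu(\Theta^+)\le\EE\,\bar\Theta(u^{\bar c})+C\ell_j
 \le\mu(\bar\Theta)+C\ell_j ,
\]
and in the same way $\mu(\Theta^-)\ge\mu(\bar\Theta)-C\ell_j$. Letting
$j\to\infty$ gives $\mu(\mathscr D)=1$.

Finally, realise the convergence $\mu_n\to\mu$ almost surely, by Skorokhod's
theorem. Part (ii) and Section~\ref{sec:p1} then give
$\mu(h)\QQ^h=\int\QQ_\varphi\,h(\varphi)\,\mu(d\varphi)$ for every weight $h$.
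This proves part (iii).

\subsection{Conclusion of the proofs}\label{sec:p4}

\begin{proof}[Proof of Theorems~\ref{thm:main} and \ref{thm:initial}]
Let $(b_n)$ be admissible. Then $(A_n)$ is bounded in $\cC^\theta$ and converges
to $A$ as a distribution, hence locally uniformly. The functions $\varrho*b_n$
are uniformly bounded and converge locally uniformly. Under
Assumption~\ref{ass:F}, the pairs $(A_n,V_n)$ are therefore smooth and converge
to $(A,V)$ in some $\mathscr P_K$. For these pairs, \eqref{eq:smooth} is
\eqref{eq:ren}. Proposition~\ref{prop:closable} and
Sections~\ref{sec:p1}--\ref{sec:p3} give both theorems.

Suppose now that $F=0$, and let $u^n$ solve \eqref{eq:ren} from
$\varphi_n\to\varphi$. The smooth pairs $(A_n,(1+y^2)^{1/2})$ converge in some
$\mathscr P_K$, so their solutions satisfy \eqref{eq:supbound}. Their drifts
differ from that of \eqref{eq:ren} by functions which are bounded uniformly in
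$n$. On $[0,T]$, the Girsanov densities thus have uniformly bounded second
moments, and \eqref{eq:supbound} holds for $u^n$ as well.

For each integer $M$, fix a function $F_M$ which satisfies
Assumption~\ref{ass:F} and vanishes on $[-M,M]$. Let $\mathscr D_M$ be the
associated set, and put $\mathscr D:=\bigcap_M\mathscr D_M$. This set satisfies
(i). On the event $\{\sup_{[0,T]\times\T}|u^n|<M\}$, the process $u^n$ coincides
on $[0,T]$ with the solution for $F_M$. By \eqref{eq:supbound}, the laws of these
two processes are close in total variation for large $M$, uniformly in $n$. Hence
(ii) for the functions $F_M$ implies (ii) for $F=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:counterterm}]
(i) Equation \eqref{eq:plain} is \eqref{eq:smooth} for the pair
$(A_n,V_n-\frac12(A_n')^2)$. It suffices to check that $A_n'$ is uniformly
bounded and converges in $L_{1,\rm loc}$. The preceding proof then applies, with
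$-\frac12(A_n')^2$ added to every potential.

If $(b_n)$ is bounded in $\cC^{\gamma'}$ with $\gamma'>-2$, then $(A_n')$ is
bounded in $\cC^{\gamma'+2}$, and both properties follow. If $b_n=m_n'$, then
$A_n'=-4\,\mathfrak k*m_n$, where $\mathfrak k$ is the bounded, rapidly decaying
function with $\mathfrak k'=\delta_0-\varrho$. Thus $A_n'$ is bounded in
$L_\infty$ and $A_n''$ is bounded in $L_1$. This gives compactness in
$L_{1,\rm loc}$, and the only possible limit is $A'$.

(ii) Put $B_n(y):=n^{-1}\zeta(y)\sin(ny)$ and $b_n:=-\frac14B_n'''$. The
functions $B_n$ are uniformly Lipschitz and tend to zero uniformly, so $b_n$ has
the stated properties. Let $V_F(y):=-2\int_0^yF$. Then \eqref{eq:plain} is
\eqref{eq:smooth} for the pair $(B_n,V_F-\frac12(B_n')^2)$. Since
$(B_n')^2\to\frac12\zeta^2$ weakly-$*$, these pairs converge to
$(0,V_F-\frac14\zeta^2)$. The limit is a smooth pair with drift
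$F+\frac14\zeta\zeta'$. Its solutions depend continuously on the initial
condition, so $\mathscr D=\X$. The constant sequence is also an approximation of
this pair, so $\QQ_\varphi$ is the law of the classical solution.
\end{proof}

\section{Concluding remarks}\label{sec:conclusion}

The law of \eqref{eq:main} is controlled by the H\"older norm of the third
primitive of the drift, and one counterterm is enough on the whole subcritical
range. The argument leaves the following questions unanswered.
\begin{enumerate}[label=(\roman*)]
 \item We do not know whether $\mathscr D=\X$ in general. This would follow from
 equicontinuity of the approximating semigroups in the initial condition.
 \item Our results do not say whether the solution is a function of the noise.
 \item The critical choices $A=\kappa\mathbf 1_{(0,\infty)}$ and
 $A=\kappa\log|y|$ correspond to skew Brownian motion and to Bessel processes
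 \cite{EAZ}. For them, the error in Lemma~\ref{lem:midpoint} does not decay near
 the zeros of the path, and one would have to exploit the sparsity of these
 zeros.
 \item We have identified an invariant measure, but not the rate at which it is
 approached. Reversibility is essential to the proof, so non-gradient systems and
 the fractional equations of \cite{DHL26} are outside its scope.
\end{enumerate}

\end{document}
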